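\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\les{\lesssim}
\def\eps{\epsilon}
\def\la{\langle}
\def\ra{\rangle}
\def\tq{{\tilde q}}
\def\mH{{\mathcal H}}
\def\mD{{\mathcal D}}
\def\mV{{\mathcal V}}
\def\mR{{\mathcal R}}
\def\sg{{\mathsf g}}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\begin{document}

\title[The log-log law for derivative NLS on the half line]{The log-log law for the derivative nonlinear Schr\"odinger equation on the half line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how singularities form for the derivative nonlinear Schr\"odinger (DNLS) equation on the half line with zero Dirichlet data, for all $H^1$ solutions of mass less than $4\pi$, which is twice the blowup threshold. Every such solution that blows up at a finite time $T$ satisfies $\|q_x\|_2^2=(5+o(1))\log|\log(T-t)|/(T-t)$. It concentrates exactly one standing soliton, which approaches the boundary at an explicit rate. Blowup is stable, it occurs for all nonzero data of nonpositive energy in this mass range, and it does not occur at the threshold mass $2\pi$. The boundary destroys the conservation of the scattering data. We nevertheless control the radiation by following a pole of the Weyl function, and we capture the exponentially small loss of mass by a monotonicity formula with Agmon weights.
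\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the formation of singularities for the derivative nonlinear Schr\"odinger (DNLS) equation on the half line,
\be\label{dnls}\left\{\begin{array}{l}
iq_t+q_{xx}-i(|q|^2q)_x=0,\quad x\in\R^+,\ t\in\R^+,\\
q(x,0)=G(x)\in H^1_0(\R^+),\quad q(0,t)=0.
\end{array}\right.
\ee
The equation is a model for Alfv\'en waves in a magnetized plasma \cite{MOMT}. The flow preserves the mass and the energy,
$$
M=\int|q|^2,\qquad E=\int|q_x|^2-\tfrac32|q|^2\Im(\bar qq_x)+\tfrac12|q|^6,
$$
and the scaling $q\mapsto\lambda^{1/2}q(\lambda x,\lambda^2t)$ leaves the mass invariant.

On $\R$ the equation is completely integrable \cite{KN} and solutions do not blow up. Global wellposedness in $H^1$ was obtained in \cite{HO} for $M<2\pi$ and in \cite{Wu2} for $M<4\pi$. It is now known for all data in $H^{1/2}$ \cite{BP} and in $L^2$ \cite{HKNV}. For the circle see \cite{BP2}.

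A boundary changes the picture. Smooth solutions on the half line were studied by inverse scattering in \cite{Le}. Erdo\u gan, G\"urel and Tzirakis \cite{EGT} developed the local theory in Sobolev spaces, allowing nonzero boundary data, and proved global wellposedness for small data in $H^1$. For \eqref{dnls} the sharp Gagliardo--Nirenberg inequality gives global existence when $M<2\pi$. Beyond this mass, Wu \cite{Wu1} showed that $H^2$ data with negative energy and finite variance blow up in finite time, and gave the lower bound $\|q_x\|_2\gtrsim(T-t)^{-1/2}$. See \cite{Tan} for an interval. These results come from a virial identity and do not describe the singularity. As far as we know, the rate, the profile and the location of blowup have not been determined for any solution of \eqref{dnls}.

Our first theorem determines all three, for every blowup solution with $M<4\pi$. Let
$$
Q(x)=\frac2{\sqrt{\cosh2x}},\qquad R(x)=Q(x)\exp\Big(-\frac{3i}4\int_x^\infty Q^2\Big).
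$$
Then $e^{it}R$ is the standing soliton of the equation on $\R$. It has mass $2\pi$ and energy zero.

\begin{theorem}\label{thm:loglog}
Let $G\in H^1_0(\R^+)$ with $\|G\|_2^2<4\pi$, and suppose that the solution of \eqref{dnls} blows up at a finite time $T$. Then
$$
\lim_{t\to T}\frac{(T-t)\|q_x(t)\|_2^2}{\log|\log(T-t)|}=5.
$$
More precisely, there are $\lambda(t)$, $x(t)$, $\gamma(t)$ such that, with $q$ extended by zero,
$$
e^{-i\gamma(t)}\lambda(t)^{1/2}q\big(\lambda(t)\cdot+x(t),t\big)\to R\quad\text{in }\dot H^1(\R)\cap L^\infty(\R),
$$
$$
\lambda(t)^2=(1+o(1))\frac{2\pi(T-t)}{\log|\log(T-t)|},\qquad
\frac{x(t)}{\lambda(t)}=\Big(\frac12+o(1)\Big)\log\log|\log(T-t)|.
$$
The mass that concentrates at the boundary is exactly $2\pi$:
\be\label{quant}
\lim_{\varrho\to0}\limsup_{t\to T}\Big|\int_0^\varrho|q(x,t)|^2dx-2\pi\Big|=0.
\ee
\end{theorem}

We next describe the set of data to which this applies.

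\begin{theorem}\label{thm:set}
Let $\mathcal B$ be the set of $G\in H^1_0(\R^+)$ with $M<4\pi$ whose solution blows up in finite time. Then\\
i) $\mathcal B$ is open in $H^1_0(\R^+)$,\\
ii) $\mathcal B$ contains every nonzero $G$ with $M<4\pi$ and $E\le0$, and hence data of every mass in $(2\pi,4\pi)$,\\
iii) $\mathcal B$ contains no $G$ with $M\le2\pi$.
\end{theorem}

\begin{rmk}
The law for $\lambda$ is that of the $L^2$-critical NLS equation. There it was predicted in \cite{LPSS}, and proved by Perelman \cite{Pe} and by Merle and Rapha\"el \cite{MR1,MR2} for data near the ground state. See \cite{KK} for a log-log lower bound for radial solutions of any mass. For NLS the log-log regime coexists with a faster one, and blowup occurs at the threshold mass; see \cite{BW,Ra}. Theorem~\ref{thm:loglog} assumes no closeness to the soliton, and it has no exceptional solutions. We do not treat nonzero boundary data, nor the range $M\ge4\pi$, in which two solitons could concentrate together.
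\end{rmk}

The proof has two parts. In the first we identify the soliton with a pole $z(t)$ of the Weyl function of the Kaup--Newell problem. We remove it by a B\"acklund transformation, as in \cite{PSS,BP}. Since $M<4\pi$, the remainder has mass below $2\pi$ and its energy is coercive. The Weyl function obeys a Riccati equation in time, driven by the Neumann trace; equations of this kind go back to Sakhnovich, see \cite{Sa}. This gives a system of ODEs for the pole and its residue. We deduce that the radiation is negligible and that
$$
-\lambda\lambda_t\approx\beta\approx8e^{-2x(t)/\lambda(t)},
$$
where $\beta$ is the normalized squared modulus of the residue. Thus the repulsion of the boundary drives the collapse.

The drift of $\beta$ is smaller than any power of $\beta$, and it is the subject of the second part. We combine a localized virial identity, in the spirit of \cite{OT}, with a localized mass. Functionals of this type appear in \cite{MR2}. Here we choose weights that follow the Agmon distance of an inverted harmonic oscillator. The functional is then monotone up to an error of size about $e^{-\pi/\beta}$, and it yields both the upper and the lower bound on the rate. We need no self-similar profile and no spectral property of a linearized operator.

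The paper is organized as follows. Section~\ref{sec:notion} recalls the local theory and the conservation laws. In Section~\ref{sec:back} we find the soliton and remove it. Section~\ref{sec:apriori} contains the a priori estimates for the spectral data and for the profile. The monotonicity formula is proved in Section~\ref{sec:mono}, and the theorems in Section~\ref{sec:proof}. The Appendix states the results we quote and verifies the properties of the B\"acklund transformation.

\subsection{Notation}
Integrals and norms in $x$ are over $\R^+$ unless we indicate otherwise. We write $A\sim B$ if $A\les B\les A$, $\la x\ra=\sqrt{1+x^2}$, and $E_+=\max(E,0)$. The increment of a function over a time interval is denoted by $\Delta$. The function $\chi$ is smooth and nondecreasing, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Throughout, $0<\alpha<\frac1{10}$ is fixed so that
$$
M<4\pi-16\alpha,
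$$
and all constants may depend on $\alpha$.

\section{Notion of a solution}\label{sec:notion}

By \cite[Theorem 1.2]{EGT}, the problem \eqref{dnls} has a unique maximal solution $q\in C([0,T);H^1_0(\R^+))$. It depends continuously on $G$, and $\|q_x(t)\|_2\to\infty$ as $t\to T$ if $T<\infty$. By \cite[Section 4]{EGT}, on compact subintervals $q$ is a limit of $H^2$ solutions, and the Neumann trace
$$
g(t)=q_x(0,t)\in L^2_{loc}([0,T))
$$
depends continuously on $G$. The identities below are derived for $H^2$ solutions and extend by this approximation. They hold for almost every $t$, and the functions of time that we differentiate are locally absolutely continuous.

Let $v=q\exp(\frac{3i}4\int_x^\infty|q|^2)$. The $L^2$ norms of $v_x$ and $q_x$ are comparable on every half line. Put
$$
\rho=|v|^2,\qquad j=\Im(\bar vv_x),\qquad p=j+\tfrac14\rho^2,\qquad e=|v_x|^2-\tfrac1{16}\rho^3.
$$
Then $iv_t+v_{xx}+(j+\frac3{16}\rho^2)v=0$, and (cf.\ \cite{Wu1})
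$$
\rho_t+2j_x=0,\qquad p_t+(2e-\tfrac12\rho_{xx})_x=0.
$$
The mass and the energy $E=\int e$ are conserved. The momentum $P=\int p$ is nondecreasing:
\be\label{mom}
P'=|g|^2.
\ee
If $\phi$ is smooth with $\phi(0,t)=0$, $\psi$ is Lipschitz, and they are bounded together with the derivatives that appear below, then
\be\label{virial}
\frac d{dt}\int\phi p+\psi\rho=\int2\phi_xe-\tfrac12\phi_{xxx}\rho+\phi_tp+2\psi_xj+\psi_t\rho.
\ee

\section{Removing the soliton}\label{sec:back}

For $q\in H^1_0(\R^+)$ and $\Im\zeta>0$ consider the Kaup--Newell system in the form
\be\label{kn}
f_x=\begin{pmatrix}-i\zeta/2&q\\ \zeta\bar q/2&i\zeta/2\end{pmatrix}f.
\ee
The ratio $\mu=f_1/f_2$ takes values in the Riemann sphere and solves
\be\label{ric}
\mu_x=q-i\zeta\mu-\tfrac\zeta2\bar q\mu^2.
\ee
Since $q\to0$ at infinity, the $L^2$ solutions of \eqref{kn} form a one dimensional space, which depends analytically on $\zeta$ and continuously on $q$. From now on $f$ is a nonzero such solution and $\mu$ is its ratio. Wherever $\mu$ is finite on $[x,\infty)$,
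\be\label{ricint}
\mu(x)=-\int_x^\infty e^{i\zeta(x'-x)}\big(q-\tfrac\zeta2\bar q\mu^2\big)dx'.
\ee
The Weyl function is $m(\zeta)=\mu(0,\zeta)$.

Given $z$ with $\Im z>0$, take $f$ at $\zeta=z$ and set
$$
d=|f_2|^2-\tfrac z2|f_1|^2,\qquad\vartheta=-\arg d\in[0,\pi-\arg z],\qquad\Gamma=\bar d/d,
$$
$$
S=-2\Im z\,\frac{f_1\bar f_2}{\bar d},\qquad\tq=\Gamma^2(q-S).
$$
A tilde will denote any object attached to $\tq$. The following properties of this B\"acklund transformation are essentially known \cite{PSS,BP}. We verify them in our normalization in the Appendix.

\begin{lemma}\label{lem:back}
i) We have $|q|^2-|\tq|^2=-4\vartheta_x$. In particular $4\vartheta(x)\le\int_x^\infty|q|^2$.\\
ii) The function $\nu=\Gamma\mu$ solves \eqref{ric} with $(q,\zeta)$ replaced by $(\tq,\bar z)$, and
\be\label{inv}
q=\bar\Gamma^2\tq+S,\qquad\Gamma=\frac{2-\bar z|\nu|^2}{2-z|\nu|^2},\qquad S=-\frac{4\Im z\,\bar\Gamma\nu}{2-\bar z|\nu|^2}.
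\ee
iii) If $z$ is a pole of $m$, then $\tq\in H^1_0(\R^+)$,
\be\label{mm}
m(\zeta)=\frac{z^2}{\bar z^2}\,\frac{\zeta-\bar z}{\zeta-z}\,\tilde m(\zeta),
\ee
\be\label{cons}
M=\tilde M+4(\pi-\arg z),\qquad P=\tilde P+4\Im z,\qquad E=\tilde E-2\Im z^2.
\ee
\end{lemma}

Part i) is also an a priori bound: if $4(\pi-\arg\zeta)>M$, then $\mu(\cdot,\zeta)$ is bounded. In particular $m$ is a meromorphic function.

\begin{lemma}\label{lem:weyl}
Along the flow of \eqref{dnls},
\be\label{weyl}
m_t=-i\zeta^2m+ig+\tfrac{i\zeta}2\bar g\,m^2.
\ee
\end{lemma}
\begin{proof}
A direct calculation shows that \eqref{dnls} is the compatibility condition of \eqref{ric} and
$$
\mu_t=(\zeta+|q|^2)\mu_x+iq_x+\tfrac{i\zeta}2\bar q_x\mu^2.
$$
Take an $H^2$ solution and $\zeta$ with $4(\pi-\arg\zeta)>M$. The difference of the two sides is an $L^2$ solution of $F_x=-\zeta(i+\bar q\mu)F$. Nonzero solutions of this equation grow exponentially, so the difference vanishes. At $x=0$ this is \eqref{weyl}. Thus $m$ evolves by M\"obius maps that are entire in $\zeta$ and continuous in $g\in L^2_{loc}$. The claim extends to all $\zeta$ and to $H^1$ solutions.
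\end{proof}

\begin{lemma}\label{lem:pole}
There is $c_0>0$ with the following property. If $q\neq0$ and $E\le c_0\|q_x\|_2^2$, then $m$ has exactly one pole $z$ with $\arg z<\frac\pi2+3\alpha$. It is simple, and
$$
4\alpha\le\arg z\le\tfrac\pi2+\alpha,\qquad|z|\sim P\sim\|q_x\|_2,\qquad\tilde M\le2\pi-12\alpha,\qquad\tilde E\sim\|\tq_x\|_2^2.
$$
If we scale so that $|z|=1$, then for $|\zeta-z|\le\alpha/2$,
\be\label{mub}
|\tilde\mu(x,\zeta)|\les\int_x^\infty e^{-c(x'-x)}|\tq(x')|dx'\les1.
\ee
\end{lemma}
\begin{proof}
Scale so that $\|q_x\|_2=1$. If $c_0$ is small then $\|v\|_6\gtrsim1$, hence $\|v\|_4\gtrsim1$, and \eqref{gw} gives $P\sim1$. Extend $q$ by zero and approximate it in $H^1(\R)$ by potentials for which the trace formulas \eqref{trace} hold.

By the formula for $M$, such a potential has at most one eigenvalue $z_0$ with $\arg z_0<\frac\pi2+\alpha$, and then $\arg z_0\ge4\alpha$. Put $z_0=0$ if there is none. The other eigenvalues satisfy $(\Im z_j)^2\les-(\pi-\arg z_j)\Im z_j^2$. The Cauchy--Schwarz inequality therefore gives
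$$
(P-4\Im z_0)^2\les E+2\Im z_0^2,
$$
so $|z_0|\gtrsim1$ when $c_0$ is small. Also $|z_0|\les\|q\|_\infty^2\les1$. Otherwise, after rescaling $f_1$, the system \eqref{kn} would be a small perturbation of a constant hyperbolic system, and would have no solution in $L^2(\R)$. Hence $z_0\to z$ along a subsequence. The solutions decaying at $\pm\infty$ depend continuously on the potential and on $\zeta$. For the limit potential, the one decaying at $-\infty$ has $f_2(0)=0$. So $z$ is a pole of $m$.

The bound for $\tilde M$ follows from \eqref{cons}, and the one for $\tilde E$ then follows from \eqref{gn}. By \eqref{cons} applied to $\tq$, every pole of $\tilde m$ has argument at least $\frac\pi2+3\alpha$. By \eqref{mm}, $z$ is unique and simple. Finally let $|z|=1$ and $|\zeta-z|\le\alpha/2$. Lemma~\ref{lem:back} i) for $\tq$ gives
$$
-\arg\big(1-\tfrac\zeta2|\tilde\mu|^2\big)\le\tfrac\pi2-3\alpha\le\pi-\arg\zeta-\alpha.
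$$
Thus $|\tilde\mu|\les1$, and \eqref{mub} follows from \eqref{ricint}.
\end{proof}

Since $P\les\|q_x\|_2$ and $P$ is nondecreasing, there is $c_1>0$ such that
\be\label{hyp}
q\neq0,\qquad E\le c_1\|q_x(t_0)\|_2^2
\ee
implies that Lemma~\ref{lem:pole} applies for all $t\in[t_0,T)$. The condition \eqref{hyp} holds if $E\le0$ and $G\ne0$. It also holds if $T<\infty$ and $t_0$ is close to $T$. We assume it from now on, and $\tq$ always refers to the pole $z(t)$.

\section{A priori estimates}\label{sec:apriori}

Let $r\neq0$ be the residue of $m$ at $z$, and expand
$$
m(\zeta)-\frac r{\zeta-z}+\frac r{\zeta+z}=n_0+n_1(\zeta-z)+n_2(\zeta-z)^2+\cdots.
$$
The two fractions are the contributions of the soliton and of its mirror image. We set
$$
\kappa=|z|,\qquad\beta=\frac{|r|^2}\kappa,\qquad\eps^2=\frac{\tilde E+|E|}{\kappa^2},\qquad h=g-2zr,
$$
$$
\mH=\tilde E+|E|-\Im z\,|r|^2-2\Im(\bar z^2\bar rn_0).
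$$
The quantities $\beta$, $\eps$ and $\mH/\kappa^2$ are scale invariant. They and $\kappa$ depend continuously on $q\in H^1_0$. We will often use scaling to make $\kappa=1$ at a given time.

\subsection{Estimates for the spectral data}
The first lemma shows that $\mH$ measures the energy of the radiation.

\begin{lemma}\label{lem:static}
Let $\kappa=1$. Then
\be\label{basic}
|r|+|n_0|+|n_1|+|n_2|+|\tilde P|\les\eps\les1,\qquad|\Re z|\les\eps^2.
\ee
Moreover, let $\tilde v=\tq\exp(-\frac{3i}4\int_0^x|\tq|^2)$ and $u=\tilde v-2irxe^{-x}$. Then
\be\label{coer}
\|u_x\|_2^2\les\mH+C\eps^4,\qquad|n_0|\les\|u_x\|_2+\eps^3.
\ee
\end{lemma}
\begin{proof}
We have $\|\tq_x\|_2\les\eps$, so $|\tq|\les\eps\sqrt x$, and $|\tilde\mu|\les\eps\sqrt{1+x}$ by \eqref{mub}. Now \eqref{basic} follows from \eqref{mm}, Cauchy's estimates, and $2\Im z^2=\tilde E-E$.

For \eqref{coer} we may assume that $\eps$ is small, so that $z=i+O(\eps^2)$. By \eqref{ricint}, $\tilde m(\zeta)=-\int e^{i\zeta x}\tilde v+O(\eps^3)$ near $z$. Then \eqref{mm} gives
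$$
r=-2i\int e^{-x}\tilde v+O(\eps^3),\qquad n_0=2\int(x-1)e^{-x}\tilde v+O(\eps^3).
$$
Therefore $\int e^{-x}u=O(\eps^3)$ and $n_0=2\int xe^{-x}u+O(\eps^3)$, which proves the bound for $n_0$. Since $(xe^{-x})''=(x-2)e^{-x}$ and $\|(xe^{-x})'\|_2^2=\frac14$,
$$
\|\tilde v_x\|_2^2=|r|^2-2\Im(\bar rn_0)+\|u_x\|_2^2+O(\eps^4).
$$
Also $\|\tilde v\|_6^6=\|u\|_6^6+O(\eps^6)$, because $|u|\les\eps\sqrt x$. Hence
$$
\mH=|E|+\|u_x\|_2^2-\tfrac1{16}\|u\|_6^6+O(\eps^4).
$$
As $\|u\|_2^2\le2\pi-11\alpha$, we conclude by \eqref{gn}.
\end{proof}

\begin{lemma}\label{lem:ode}
Let $N=|n_0|+|n_1|$. At times when $\kappa\sim1$ we have
\begin{align}
z'&=\tfrac i2z\bar gr,\qquad r'=-iz^2r+iz\bar gn_0r,\label{zr}\\
n_0'&=-iz^2n_0+ih-\tfrac i{4z}\bar gr^2+O(|g|\eps N),\label{n0}\\
n_1'&=-iz^2n_1-2izn_0+O(|g|\eps^2),\label{n1}\\
n_2'&=-iz^2n_2-2izn_1-in_0+O(|g|\eps^2),\label{n2}\\
\tilde P'&=|h|^2+2\Re(\bar zh\bar r),\label{Pt}\\
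|\mH'|&\les|r|\eps(|g|+\eps)(N+\eps^3).\label{Ht}
\end{align}
\end{lemma}
\begin{proof}
Insert $m=\frac r{\zeta-z}+m_0+m_1(\zeta-z)+\cdots$ in \eqref{weyl}, noting that $m_0=n_0-\frac r{2z}$ and $m_1=n_1+\frac r{4z^2}$. The singular terms give \eqref{zr}. The constant term gives
$$
n_0'=-iz^2n_0+ih+\tfrac i2\bar g\Big(2rn_0+zn_0^2+3zrn_1-\frac{r^2}{2z}\Big),
$$
which is \eqref{n0}. The next two terms give \eqref{n1} and \eqref{n2}; the further Taylor coefficients that enter are $O(\eps)$ as in \eqref{basic}. By \eqref{mom} and \eqref{cons}, $\tilde P'=|g|^2-2\Re(\bar zg\bar r)$, which is \eqref{Pt}.

For \eqref{Ht}, write $\equiv$ for equality modulo its right hand side. Using $\frac i4\bar gr=z'/(2z)$ and $\bar z^2/z^2=1+O(\eps^2)$, we find
\begin{align*}
\tilde E'=2(\Im z^2)'&=4\kappa^2\Re z\,|r|^2+2\Re(\bar z^2h\bar r),\\
(\Im z\,|r|^2)'&\equiv4(\Im z)^2\Re z\,|r|^2+\Im z'\,|r|^2,\\
2\Im(\bar z^2\bar rn_0)'&\equiv2\Re(\bar z^2h\bar r)-\Im z'\,|r|^2.
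\end{align*}
Thus $\mH'\equiv4(\Re z)^3|r|^2\equiv0$.
\end{proof}

\begin{proposition}\label{prop:dyn}
Assume \eqref{hyp} and $\eps(t_0)^2\le K_0\beta(t_0)$, and let $T_1=\min(T,t_0+1/E_+)$. On $[t_0,T_1)$ we have
\be\label{dyn1}
\eps^2\sim\beta,\qquad T_1-t\les\kappa^{-2}\beta^{-1},
\ee
with constants depending only on $\alpha$ and $K_0$. If $T_1=T$, then $\kappa^2\beta\to\infty$. In this case, for $t$ close to $T$, the quantity $\Omega=2(T-t)\kappa^2$ satisfies
\be\label{dyn2}
\Omega\sim\beta^{-1},\qquad\Omega\beta=1+O(\beta^{1/32}),\qquad\text{and}\qquad|\mH|+|E|\les\kappa^2\beta^{17/16}.
\ee
\end{proposition}
\begin{proof}
Step 1. We show that $\eps^2\les\beta$; the converse is in \eqref{basic}. Let $ds=\kappa^2dt$ and $\sg=\kappa^{-3/2}|g|$. By \eqref{zr}, \eqref{mom} and $\tilde P/\kappa=P/\kappa-4\sin\arg z$,
\be\label{crude}
\begin{gathered}
(\log\kappa)_s=O(\sg\sqrt\beta),\qquad(\tilde P/\kappa)_s=\sg^2+O(\sg\sqrt\beta),\\
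(\log\beta)_s=\eps^2-2E_+\kappa^{-2}+O(\sg\eps).
\end{gathered}
\ee
Suppose that $\eps^2\ge K\beta$ with $K$ large. Then $\mH\sim\kappa^2\eps^2$, and \eqref{Ht} gives $|(\log\mH)_s|\les\sqrt\beta(\sg+\eps)$. Hence
$$
L=\log\frac{\kappa^2\beta}\mH+K_1\frac{\tilde P}\kappa+2E_+(t-t_0)
$$
satisfies
$$
L_s\ge\eps^2+K_1\sg^2-C\sg\eps-CK_1\sqrt\beta(\sg+\eps)\ge0,
$$
if we choose first $K_1$ and then $K$ large. Since $L=\log(\beta/\eps^2)+O(1)$ at such times, the claim follows.

Step 2. Introduce the slow time $\sigma=\int_{t_0}^t\kappa^2\beta\,dt$. On any interval, \eqref{crude} gives
\be\label{slow}
\int\sg^2ds\les1+\Delta\sigma,\qquad|\Delta\log\kappa|+|\Delta\log\beta|\les1+\Delta\sigma.
\ee
Let $I$ be an interval with $\Delta\sigma\le1$. Scale so that $\kappa=1$ at its left endpoint, and let $b$ be the value of $\beta$ there. On $I$ we have $\kappa\sim1$ and $\eps^2\sim\beta\sim b$. Also $|I|\les1/b$ and $\int_I|g|^2\les1$. Lemma~\ref{lem:ode} gives
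\begin{align*}
(\bar rn_0)'&=ih\bar r+\mathcal E,&(\bar z\bar n_0n_1)'&=-2i\kappa^2|n_0|^2+O(\sqrt b|h|)+\mathcal E,\\
(\bar z\bar rn_0)'&=i\bar zh\bar r+\mathcal E,&(\bar z\bar n_1n_2)'&=-2i\kappa^2|n_1|^2+O(\sqrt b|n_0|)+\mathcal E,
\end{align*}
where $\mathcal E$ denotes terms $O(b^2+b^{3/2}|g|)$. Their integrals over $I$ are $O(b)$, as are the four differentiated quantities. Therefore $\int_Ih\bar r$ and $\int_I\bar zh\bar r$ are $O(b)$. From \eqref{Pt}, and then from the two identities on the right, we obtain successively
$$
\int_I|h|^2\les b^{1/2},\qquad\int_I|n_0|^2\les b^{1/4},\qquad\int_I|n_1|^2\les b^{1/8}.
$$
By \eqref{zr},
$$
(\log\kappa)'=\Im z|r|^2+\tfrac12\Im(h\bar r),\qquad(\log|r|^2)'=\tilde E-E+O(|g||n_0|).
$$
These, \eqref{Ht} and the Cauchy--Schwarz inequality yield the scale invariant estimates
\be\label{fine}
\begin{gathered}
\Delta\log\kappa=\Delta\sigma+O(b),\qquad|\Delta\mH|\les\kappa^2b^{17/16},\\
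\Delta\log\beta=\int_I(\mH-2E_+)dt+O(b^{1/8}).
\end{gathered}
\ee

Step 3. We claim that for $t<t'$ and every $\eta>0$,
\be\label{growth}
\kappa(t')\gtrsim e^{c\Delta\sigma}\kappa(t),\qquad\beta(t')\ge c_\eta e^{-\eta\Delta\sigma}\beta(t).
\ee
Since $\kappa\sim P$ and $P$ is nondecreasing, for the first bound it suffices to show that $P$ doubles within a bounded amount of slow time. If $\beta(t)$ is small, this follows from \eqref{fine} and $P=4\kappa(1+O(\sqrt\beta))$. If not, we integrate the last equation of \eqref{crude}. Using $(\log P)_s\sim\sg^2$ and $\beta\les1$, we get
$$
\Delta\sigma\les1+|\log\beta(t)|+\Delta\log P,
$$
and the doubling follows again.

By \eqref{coer} we have $\mH\ge-C\kappa^2\beta^2$. So \eqref{fine} gives $\Delta\log\beta\ge-Cb^{1/8}-2E_+|I|$. Choose a level of $\beta$ below which $Cb^{1/8}\le\eta$, and sum this inequality starting from the last time in $[t,t']$ at which $\beta$ is at least that level, or from $t$ if there is none. This proves the second bound.

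Step 4. By \eqref{growth}, both $\kappa^2\beta$ and $\kappa^2\beta^{17/16}$ grow at least like $e^{c\Delta\sigma}$. Since $dt=d\sigma/(\kappa^2\beta)$, we obtain \eqref{dyn1}. Let $T_1=T$, which is then finite. As $\kappa\to\infty$, \eqref{slow} shows that $\sigma\to\infty$. Thus $\Omega\sim\beta^{-1}$ and $\kappa^2\beta^{17/16}\to\infty$. Summing the bounds for $\Delta\mH$ as a geometric series gives the last estimate in \eqref{dyn2}.

Consequently $|\Delta\log\beta|\les b^{1/16}$ on the intervals of Step 2. If $b=\beta(t)$ is small, then for $0\le\sigma'-\sigma(t)\le b^{-1/32}$ the value of $\kappa^2\beta$ at slow time $\sigma'$ is
$$
\kappa(t)^2b\,e^{2(\sigma'-\sigma(t))}\big(1+O(b^{1/32})\big).
$$
By \eqref{growth}, later times contribute a relative error $O(e^{-cb^{-1/32}})$ to $T-t=\int d\sigma'/(\kappa^2\beta)$. Hence $\Omega\beta=1+O(\beta^{1/32})$.
\end{proof}

\subsection{Estimates for the profile}
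In the rest of this section and in the next one we assume that $T<\infty$ and that $t$ is close to $T$. Then Proposition~\ref{prop:dyn} applies with $T_1=T$. Constants may now depend on the solution. Note that we do not yet know that $\beta$ is small. We put
$$
\ell=\sqrt{2(T-t)},\qquad y=\tfrac12\log(8/\beta),\qquad a=\tfrac1{32}.
$$

\begin{proposition}\label{prop:prof}
There is a constant $K$ such that
\be\label{massloc}
\int_0^{K\ell}|q|^2\ge2\pi-5\alpha.
\ee
If $\beta$ is small and we scale so that $\kappa=1$, then for some $\gamma\in\R$,
\begin{gather}
\|q-e^{i\gamma}R(\cdot-y)\|_{H^1(0,4y)}\les y\sqrt\beta,\label{core}\\
|q(4y)|^2+\int_{4y}^\infty|q_x|^2\les\beta^{1+a},\label{ext}\\
\int_0^{4y}|q|^2=2\pi+2\beta+O(\beta^{1+a}).\label{coremass}
\end{gather}
\end{proposition}
\begin{proof}
Let $\kappa=1$, so that $\ell\sim\beta^{-1/2}$. Write $\tilde\mu=\tilde\mu(\cdot,z)$, and let $\nu$ be as in Lemma~\ref{lem:back}. The function $\hat\mu=2/(z\bar\nu)$ solves the same Riccati equation as $\tilde\mu$. We have $\hat\mu(0)=0$ and, by \eqref{mm}, $|\tilde\mu(0)|=|r|/(2\Im z)$. Hence $U=1/(\hat\mu-\tilde\mu)$ solves the linear equation $U_x=(iz+z\bar\tq\tilde\mu)U+\frac z2\bar\tq$. With $J(x)=z\int_0^x\bar\tq\tilde\mu$ this gives
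\be\label{U}
U=-\frac{e^{izx+J(x)}}{\tilde\mu(0)}+\frac z2\int_0^xe^{iz(x-x')+J(x)-J(x')}\bar\tq\,dx',\qquad\bar\nu=\frac2z\,\frac U{1+\tilde\mu U}.
\ee
By \eqref{mub}, $\tilde\mu$ is bounded in $L^2\cap L^\infty$, and so $J$ is bounded. Thus $\|U\|_{L^2(K\ell/2,K\ell)}\les1$ for $K\ge1$. For large $K$ there is therefore a point $x\le K\ell$ with $\vartheta(x)\les|\nu(x)|^2\les1/K$. Since $4\vartheta(0)\ge2\pi-4\alpha$, Lemma~\ref{lem:back} i) gives \eqref{massloc}.

Now let $\beta$ be small. On $[0,4y]$ we have $|\tq|+|\tilde\mu|\les\sqrt{\beta y}$ and $|J|\les\beta y^2$. Also $z=i+O(\beta)$. By \eqref{U}, the distance on the Riemann sphere from $\nu$ to $-\sqrt2e^{i\gamma}e^{y-x}$ is $O(\sqrt{\beta y})$, for a suitable $\gamma$. If we insert the latter function, $z=i$ and $\tq=0$ in \eqref{inv}, we get exactly $e^{i\gamma}R(x-y)$. The functions $\Gamma$ and $S$ in \eqref{inv} are smooth on the sphere, and so are the vector fields in the Riccati equation for $\nu$. Thus $q-e^{i\gamma}R(\cdot-y)$ is $O(\sqrt{\beta y})$ on $[0,4y]$, and its derivative is $O(\sqrt{\beta y}+|\tq_x|)$. This proves \eqref{core}.

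By \eqref{coer} and \eqref{dyn2}, $\|u_x\|_2+|n_0|\les\beta^{17/32}$. Since $e^{-2y}\sim\beta$, we deduce that
$$
\|\tq_x\|_{L^2(2y,\infty)}\les\beta^{17/32},\qquad|\tq(x)|\les\sqrt x\,\beta^{17/32}\quad\text{for }x\ge2y.
$$
The equation $\nu_x=\tq-i\bar z\nu-\frac{\bar z}2\bar\tq\nu^2$ is stable for increasing $x$. Both $|\nu(2y)|\les\sqrt{\beta y}$ and $\|\tq\|_\infty$ are small. Hence $\nu$ stays small for $x\ge2y$, where $|\nu|_x\le-\frac12|\nu|+|\tq|$. It follows that
$$
|\nu(4y)|+|\nu_x(4y)|\les\sqrt y\,\beta^{17/32}.
$$
Differentiating the equation, we get $|\nu_x|_x\le-\frac12|\nu_x|+C|\tq_x|$. Therefore $\|\nu_x\|_{L^2(4y,\infty)}\les\sqrt y\,\beta^{17/32}$, and \eqref{ext} follows from \eqref{inv}.

Finally,
$$
\int_0^{4y}|q|^2=\int_0^{4y}|\tq|^2+4(\pi-\arg z)-4\vartheta(4y).
$$
The first term equals $\int_0^{4y}|2irxe^{-x}+u|^2=\beta+O(\beta^{1+a})$. The last is $O(|\nu(4y)|^2)=O(\beta^{1+a})$. By the definition of $\mH$ and \eqref{dyn2},
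$$
2\sin(2\arg z)=\tilde E-E=\beta+O(\beta^{1+a}),
$$
so the middle term is $2\pi+\beta+O(\beta^{1+a})$.
\end{proof}

We pass to the self-similar variables
$$
\xi=x/\ell,\qquad\tau=-\log\ell,\qquad V(\xi,\tau)=\ell^{1/2}v(x,t).
$$
From now on $\rho,j,p,e$ denote the densities of $V$, and a prime on a function of $\xi$ denotes $\partial_\xi$. We always have $\|V'\|_2^2\sim\Omega\gtrsim1$. When $\Omega$ is large, put $\xi_c=4y/\sqrt\Omega$. The density $p$ of $R$ is $Q^4/4$, which is even and has integral $4$. So Proposition~\ref{prop:prof} and \eqref{dyn2} give
\begin{gather}
\int_0^{\xi_c}\rho=2\pi+\frac2\Omega+O(\Omega^{-1-a}),\qquad\int_0^{\xi_c}\xi p=2\log(8\Omega)+O(\Omega^{-a}),\label{V1}\\
\sqrt\Omega\,\rho(\xi_c)+\int_{\xi_c}^\infty\big(|V'|^2+\rho^3\big)\les\Omega^{-a},\label{V2}\\
\rho^2\les\Omega\,Q^4(\sqrt\Omega\xi-y)\mathbf 1_{\xi\le\xi_c}+\Omega^{-a}.\label{V3}
\end{gather}

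\section{A monotonicity formula}\label{sec:mono}

\subsection{The weights}
Fix a small $\delta>0$. Constants may depend on $\delta$, except for those in $O(\delta)$ and $O(\sqrt\delta)$, which are absolute.

We choose two smooth functions of $X\in[0,\infty)$. The first, $k\ge0$, vanishes for $X\ge2+\delta$, is nonincreasing for $X\ge1$, and satisfies
$$
\big|k-\sqrt{(4-X^2)_+}\big|\le\delta,\qquad X+kk'\ge c>0.
$$
For example, take $k^2=\Xi(4+2\delta'X-(1-\delta')X^2)$ with $\delta'\ll\delta^2$. Here $\sqrt\Xi$ is smooth and vanishes on $(-\infty,0]$, $0\le\Xi'\le1$, and $\Xi'=1$ on $[\delta',\infty)$. Put $\Lambda(X)=\int_X^\infty k$, so that $\Lambda(0)=\pi+O(\delta)$. The second function, $A$, satisfies $A>0$ and $A'>0$, the quotient $A/X$ is nondecreasing for $X\ge1$, and
$$
A=\sqrt{X^2-4}\quad\text{for }X\ge2+\delta.
$$

Let $\omega$ be a large parameter, and let $X=\xi/\sqrt\omega$. Define
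$$
\Theta=\sqrt\omega\,\chi(\sqrt\omega\xi)A(X)e^{-\omega\Lambda(X)},\qquad\theta=\Theta',
$$
$$
\Upsilon=\tfrac12\sqrt\omega\,(A-\delta X^{-3})\mathbf 1_{X\ge2+\delta},\qquad\Psi=\tfrac12\int_0^\xi(\xi\theta+\Theta-4\theta\Upsilon)d\xi,
$$
$$
\mV=\frac{\xi\Theta}{2\theta}-2\Upsilon^2+\tfrac12(\log\theta)''\quad\text{where }\theta>0,
$$
and
$$
\omega_*=\Psi(\infty),\qquad\phi=\xi-\Theta,\qquad\psi=\omega_*-\Psi,\qquad\xi_0=\frac2{\sqrt\omega},\qquad\theta_0=\omega e^{-\omega\Lambda(0)}.
$$

\begin{lemma}\label{lem:weights}
For large $\omega$ the following hold.\\
i) $\xi\theta\ge\Theta\ge0$. On $[0,\xi_0]$ we have $\theta\les\theta_0\sim\theta(\xi_0)$ and $\theta\mV\ge-C\omega\theta_0$.\\
ii) For $\xi\ge\xi_0$,
$$
\mV\gtrsim\frac{\la X\ra^{-2}}{k+\omega^{-1}},\qquad\theta\gtrsim e^{-\omega\Lambda},\qquad(\log\theta)'=\sqrt\omega\,k+O\Big(\frac1{\sqrt\omega\,k}\Big).
$$
iii) The ratio $\omega_*/\omega=1+O(\sqrt\delta)$ does not depend on $\omega$, and $\phi^2\les\psi\sim\omega\la X\ra^{-2}$.
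\end{lemma}
\begin{proof}
The function $(A/X)e^{-\omega\Lambda}$ is nondecreasing for $X\ge1/\omega$, because $k\ge1$ on $[0,1]$. So $\Theta/\xi$ is nondecreasing. On $[0,2\xi_0]$ we have $0\le\theta\les\theta_0$ and $|\theta''|\les\omega\theta_0$. Hence $\theta'^2/\theta\les\omega\theta_0$ on $[0,\xi_0]$, and i) follows.

For $\xi\ge\xi_0$ we have $\theta=be^{-\omega\Lambda}$, where $b=A'+\omega kA\sim1+\omega k$. Here derivatives of $A,k,b$ are taken in $X$. This gives the last two claims of ii). Let $X\le2+\delta$. Since $k'^2\les k$, we have $b'^2\les\omega b$, and also $|b''|\les\omega$. Thus $(\log\theta)''=k'+O(1/b)$, and
$$
2b\mV=\omega XA+bk'+O(1)=\omega A(X+kk')+O(1)\gtrsim\omega.
$$
For $X\ge2+\delta$ the function $\theta=X/A$ is log-convex, so
$$
\mV\ge\tfrac\omega2\big(A^2-(A-\delta X^{-3})^2\big)\gtrsim\omega X^{-2}.
$$
This proves ii).

For $X\le2+\delta$ we have $2\Psi=\xi\Theta$. For $X\ge2+\delta$ we have $2\Psi'=\sqrt\omega\,((X-A)^2+2\delta X^{-2})/A$. Therefore
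$$
\frac{\omega_*}\omega=\frac{(2+\delta)A(2+\delta)}2+\int_{2+\delta}^\infty\frac{(X-A)^2+2\delta X^{-2}}{2A}dX.
$$
The substitution $X=2\cosh s$ shows that this is $2\int_0^\infty e^{-2s}ds+O(\sqrt\delta)=1+O(\sqrt\delta)$. The bounds for $\phi$ and $\psi$ follow from the same formulas and $X-A\sim1/X$.
\end{proof}

\subsection{The functional}
Let
$$
F_\omega(\tau)=\ell^2E+\int(\phi p+\psi\rho)\,d\xi-2\pi\omega_*-2\log(8\omega_*),
$$
$$
w=\sqrt\theta\,|V|,\qquad D_\omega(\tau)=\int_0^\infty w'^2+\int_{\xi_0}^\infty\mV w^2.
$$
The estimates below are uniform in $\tau$, on a neighborhood of $\tau=\infty$ that does not depend on $\omega$.

\begin{proposition}\label{prop:mono}
There are $c,C_0>0$ such that for all large $\omega$,
$$
\frac{dF_\omega}{d\tau}\le\begin{cases}-\theta_0&\text{if }\Omega\le(1-3\delta)\omega,\\ -cD_\omega+\omega^{C_0}\theta_0&\text{otherwise.}\end{cases}
$$
\end{proposition}
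\begin{proof}
Apply \eqref{virial} with the weights $\ell\phi(x/\ell)$ and $\psi(x/\ell)$. Since $\int e\,d\xi=\ell^2E$, we get $dF_\omega/d\tau=-\mD$, where
$$
\mD=\int2\theta e-\tfrac12\theta''\rho+(\xi\theta-\Theta)p+2\Psi'j+\xi\Psi'\rho.
$$
We drop the nonnegative term $\frac14(\xi\theta-\Theta)\rho^2$. The total coefficient of $j$ is $4\theta(\frac\xi2-\Upsilon)$. Completing the square,
$$
\mD\ge\int2\theta\big|V'+i(\tfrac\xi2-\Upsilon)V\big|^2+\big(\tfrac12\xi\Theta-2\theta\Upsilon^2-\tfrac12\theta''\big)\rho-\tfrac18\theta\rho^3.
$$
The square is at least $(|V|')^2$. An integration by parts then gives
\be\label{D1}
\mD\ge\int2w'^2+\mV w^2-\tfrac18\rho^2w^2.
\ee
It remains to control the last term. We write $D=D_\omega$.

We begin with the far region. By \eqref{massloc}, the mass in $\{X\ge1\}$ is at most $2\pi-11\alpha$. Since $\theta$ decreases to $1$ for $X\ge2+\delta$, we can fix $X_1\ge3$ so that $w_1=\chi(X/X_1)w$ has $\|w_1\|_2^2\le2\pi-10\alpha$. By \eqref{gn},
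$$
\frac18\int_{X\ge2X_1}\rho^2w^2\le\frac18\int w_1^6\le(2-c)\int w'^2+\frac C\omega\int_{X_1\le X\le2X_1}w^2.
$$
Together with \eqref{D1} and Lemma~\ref{lem:weights}, this yields
\be\label{D2}
\mD\ge cD-C\omega\theta_0-\frac18\int_{X\le2X_1}\rho^2w^2,\qquad\sup_{X\le2X_1}w^2+\int_{X\le2X_1}w^2\les D.
\ee
We consider three cases. They involve a large constant $\Omega_0$, chosen in Case 3, and $\omega$ is large in terms of $\Omega_0$.

Case 1. $\Omega\le\Omega_0$. Then $\|V\|_{H^1}\les1$. Let $\eta>0$ be small. By Lemma~\ref{lem:weights} ii), the part of the nonlinear integral in \eqref{D2} where $k\le\eta$ is $O((\eta+\omega^{-1})D)$. The part where $\xi\le\xi_0$ is $O(\xi_0D)$. The remaining set is an interval $I$ on which $\theta'\ge\frac12\eta\sqrt\omega\,\theta$. Integrating by parts,
$$
\eta\sqrt\omega\int_I\rho^2w^2\le2\int_I\theta'\rho^3\les\sup_Iw^2\,\Big(\sup\rho^2+\int|V|^3|V'|\Big)\les D.
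$$
Choosing $\eta$ small and then $\omega$ large, we get $\mD\ge cD-C\omega\theta_0$. By \eqref{massloc} and the boundedness of $\rho$, there is $\xi_1\in[c,K]$ with $\rho(\xi_1)\ge c$. So $D\gtrsim\theta(\xi_1)\gtrsim e^{c\sqrt\omega}\theta_0$, and $\mD\ge\theta_0$.

In the other two cases $\Omega\ge\Omega_0$. If $\Omega_0$ is large, then \eqref{V3} and \eqref{D2} give
\be\label{D3}
\mD\ge cD-C\omega\theta_0-C\mathcal N,\qquad\mathcal N=\Omega\int_0^{\xi_c}Q^4(\sqrt\Omega\xi-y)\,w^2d\xi.
\ee

Case 2. $\Omega>(1-3\delta)\omega$. We have $\mathcal N\les\Omega\sup_{[0,\xi_c]}\theta$. If $\Omega\ge\omega^2$, then $\xi_c<\omega^{-1/2}$ and $\mathcal N=0$. Otherwise $\sqrt\omega\,\xi_c\les\log\omega$, and $\mathcal N\les\omega^2\theta_0e^{3\sqrt\omega\xi_c}\le\omega^C\theta_0$. The claim follows.

Case 3. $\Omega_0\le\Omega\le(1-3\delta)\omega$. Here the weight grows faster than the soliton decays. Indeed $\xi_c\le1$, so on $[\xi_0,\xi_c]$,
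$$
(\log\theta)'\ge(2-\delta-o(1))\sqrt\omega\ge(2+\delta)\sqrt\Omega.
$$
Regard $w$ as a function of $s=\sqrt\Omega\xi-y$, and let $L$ be a large constant. If $\Omega_0$ is large in terms of $L$, then \eqref{core} gives $|V|\sim\Omega^{1/4}e^{-s}$ for $0\le s\le L$. Also $|V|\les\Omega^{1/4}$ everywhere. Hence
$$
w(s)\les e^{-\delta(L-s_+)/2}w(L)\qquad\text{for }s\le L,
$$
with a constant independent of $L$. In particular $w(0)\le w(L)/2$, and so $\int w_s^2ds\ge w(L)^2/(4L)$. For $s\ge L$ we use $w(s)^2\le2w(L)^2+2(s-L)\int w_s^2ds$. Altogether,
$$
\mathcal N\les\sqrt\Omega\Big(e^{-\delta L}w(L)^2+e^{-4L}\int w_s^2ds\Big)\les Le^{-\delta L}D.
$$
We fix $L$ so large that $\mathcal N$ is absorbed in \eqref{D3}. Moreover,
$$
D\ge\sqrt\Omega\int w_s^2ds\gtrsim\sqrt\Omega\,w(0)^2\gtrsim\Omega\,\theta_0e^{y\sqrt{\omega/\Omega}}\gtrsim y^2\omega\theta_0.
$$
For large $\Omega_0$ the number $y$ is large, so the term $C\omega\theta_0$ is absorbed as well. Thus $\mD\ge\theta_0$.
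\end{proof}

With the constants of Proposition~\ref{prop:mono}, we call a time $\tau$ \emph{$\omega$-quiet} if
$$
\Omega\ge(1-3\delta)\omega\qquad\text{and}\qquad cD_\omega\le2\omega^{C_0}\theta_0.
$$
These times form a closed set. At all other times $dF_\omega/d\tau\le-\theta_0$. Let
$$
Z(x)=\log x+1/x,
$$
which has its minimum $Z(1)=1$ at $x=1$ only.

\begin{lemma}\label{lem:F}
As $\omega\to\infty$, the following hold uniformly in $\tau$.\\
i) $F_\omega\ge-C\omega$.\\
ii) If $\Omega\ge\omega/4$, then $F_\omega\ge2Z(\Omega/\omega_*)-o(1)$.\\
iii) If $\tau$ is $\omega$-quiet and $\omega\le\omega'\le2\omega$, then $F_{\omega'}=2Z(\Omega/\omega'_*)+o(1)$.
\end{lemma}
\begin{proof}
Let $\Omega\ge\omega/4$. On $[0,\xi_c]$ the functions $\Theta$ and $\Psi$ vanish if $\Omega\ge\omega^2$. Otherwise they are $O(e^{-c\omega})$ there, while $\int|p|\les\omega$. So on this interval we may replace $\phi$ by $\xi$ and $\psi$ by $\omega_*$, and use \eqref{V1}. Let $\mR_\omega=\int_{\xi_c}^\infty\psi\rho$. By $\phi^2\les\psi$ and \eqref{V2},
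$$
\int_{\xi_c}^\infty|\phi p|\les\Omega^{-a/2}\sqrt{\mR_\omega}.
$$
Also $\ell^2E=o(1)$ by \eqref{dyn2}. Therefore
$$
F_\omega=2Z(\Omega/\omega_*)+\mR_\omega+o(1)(1+\mR_\omega).
$$
This proves ii), and i) in this range. If $\Omega\le\omega/4$, then i) follows from $\int|\phi p|\les\sqrt{\omega\Omega}$.

For iii) we must show that $\mR_{\omega'}=o(1)$. The weight $\psi$ for $\omega'$ is $\les\omega\la X\ra^{-2}$, where $X=\xi/\sqrt\omega$. Let $\xi_2=C\log\omega/\sqrt\omega$, with $C$ so large that $\theta\ge\omega^{C_0+2}\theta_0$ for $\xi\ge\xi_2$. By Lemma~\ref{lem:weights} ii), the region $\xi\ge\xi_2$ contributes
$$
\les\omega\int_{\xi_2}^\infty\mV\rho\le\frac{D_\omega}{\omega^{C_0+1}\theta_0}\les\frac1\omega.
$$
For $\xi\ge\xi_c$, \eqref{V2} gives
\be\label{V4}
\rho(\xi)\les\Omega^{-a}(\Omega^{-1/2}+\xi).
\ee
So the region $\xi_c\le\xi\le\xi_2$ contributes $O(\omega^{-a}\log^2\omega)$.
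\end{proof}

\section{Blowup theory: The proof of Theorem~\ref{thm:loglog} and Theorem~\ref{thm:set}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:loglog}]
We first prove that
\be\label{law}
\lim_{\tau\to\infty}\frac{\pi\,\Omega(\tau)}{\log\tau}=1.
\ee
Fix $\delta$. For every large $\omega$ there are arbitrarily late $\omega$-quiet times, since otherwise $F_\omega\to-\infty$, contrary to Lemma~\ref{lem:F} i). Take $\omega_0$ large and put $\omega_n=(1+\sqrt\delta)^n\omega_0$. Let $\theta_{0,n}$ and $\omega_{*,n}$ be the corresponding values of $\theta_0$ and $\omega_*$, and let
$$
L_n=\big(\omega_n^{C_0+1}\theta_{0,n}\big)^{-1}.
$$
Choose an $\omega_0$-quiet time $\tau_0$. Let $\tau_{n+1}$ be the first $\omega_{n+1}$-quiet time in $[\tau_n+L_{n+1},\infty)$, and put $x_n=\Omega(\tau_n)/\omega_{*,n}$. Since $\tau_n$ is quiet, $x_n\ge1-O(\sqrt\delta)$.

By Proposition~\ref{prop:mono}, $F_{\omega_{n+1}}$ increases by at most $1/\omega_{n+1}$ on $[\tau_n,\tau_n+L_{n+1}]$. After that it decreases at rate at least $\theta_{0,n+1}$ until the time $\tau_{n+1}$. Lemma~\ref{lem:F} now shows that, as $n\to\infty$,
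\be\label{ladder}
Z\Big(\frac{\Omega(\tau)}{\omega_{*,n+1}}\Big)\le Z\Big(\frac{x_n}{1+\sqrt\delta}\Big)+o(1)
\ee
for every $\tau\in[\tau_n,\tau_{n+1}]$ with $\Omega(\tau)\ge\omega_{n+1}/4$. This applies to $\tau_{n+1}$, where the left side is $Z(x_{n+1})$. If $x_n\ge1+2\sqrt\delta$, the right side is at most $Z(x_n)-c_\delta+o(1)$ for some $c_\delta>0$. Otherwise it is at most $1+O(\delta)+o(1)$. Hence $x_n=1+O(\sqrt\delta)$ for all large $n$. Then \eqref{ladder} and the continuity of $\Omega$ give
$$
\Omega(\tau)=(1+O(\sqrt\delta))\,\omega_n\qquad\text{for }\tau\in[\tau_n,\tau_{n+1}].
$$
Furthermore $F_{\omega_{n+1}}(\tau_n)$ is bounded, and $F_{\omega_{n+1}}\ge-C\omega_{n+1}$. Therefore
$$
L_{n+1}\le\tau_{n+1}-\tau_n\le L_{n+1}+C\omega_{n+1}/\theta_{0,n+1}.
$$
Since $\Lambda(0)=\pi+O(\delta)$, it follows that $\log\tau=(\pi+O(\sqrt\delta))\,\omega_n$ on $[\tau_n,\tau_{n+1}]$ for large $n$. As $\delta$ is arbitrary, \eqref{law} follows.

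In particular $\beta\to0$. Set $\lambda=1/\kappa$ and $x(t)=\lambda y$. Then
$$
\lambda^2=\frac{2(T-t)}\Omega,\qquad y=\tfrac12\log\Omega+O(1),\qquad\log\tau=\log|\log(T-t)|+O(1),
$$
and \eqref{law} gives the laws for $\lambda(t)$ and $x(t)$. The convergence to $R$ follows from \eqref{core} and \eqref{ext}. Since
$$
\|R'\|_{L^2(\R)}^2=\|Q'\|_{L^2(\R)}^2+\tfrac9{16}\|Q\|_{L^6(\R)}^6=\pi+9\pi,
$$
we have $\|q_x\|_2^2=(10\pi+o(1))\lambda^{-2}$, which is the stated rate.

Finally let $M_\varrho(t)=\int(1-\chi(x/\varrho))|q|^2dx$. By \eqref{V1} and \eqref{V4}, $M_{\ell(t)}(t)\to2\pi$. For $\varrho=\ell(t)$ and $t\le t'<T$, the bounds \eqref{virial} and \eqref{V2} give
$$
|M_\varrho(t')-M_\varrho(t)|\les\frac1\varrho\int_t^T\frac{\Omega^{-a/2}}\ell\,dt''=o(1)\qquad\text{as }t\to T.
$$
This implies \eqref{quant}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:set}]
Let $G\in\mathcal B$. By Proposition~\ref{prop:dyn}, near $T$ we have $\eps^2<K_0\beta$ for some $K_0$, and $\kappa^2\beta\to\infty$. Choose $t_0<T$ at which \eqref{hyp} holds strictly and $\kappa^2\beta>C(1+E_+)$, where $C$ is the constant in the second estimate of \eqref{dyn1} for this $K_0$. These conditions are open, so they hold at time $t_0$ for all nearby data. For such data \eqref{dyn1} gives $T_1-t_0<1/(1+E_+)$. Hence $T_1=T<\infty$, which proves i).

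If $G\ne0$ and $E\le0$, we apply Proposition~\ref{prop:dyn} with $t_0=0$. Then $T_1=T$, and \eqref{dyn1} shows that $T<\infty$. Data of negative energy and any mass in $(2\pi,4\pi)$ are obtained by taking for $v$ a multiple of $\chi(x)Q(x-x_0)$ with $x_0$ large. This proves ii).

If $G\in\mathcal B$, then $\beta\to0$ by \eqref{law}, and \eqref{coremass} gives $M>2\pi$. This proves iii).
\end{proof}

\section{Appendix}

We state three known results and then prove Lemma~\ref{lem:back}. The first two are the sharp Gagliardo--Nirenberg inequality \cite{We} and an inequality of Guo and Wu \cite[Lemma 2.1]{GW}. For $0\ne v\in H^1(\R)$, with $P$ and $E$ as in Section~\ref{sec:notion},
\be\label{gn}
\frac1{16}\|v\|_6^6\le\Big(\frac{\|v\|_2^2}{2\pi}\Big)^2\|v_x\|_2^2,
\ee
\be\label{gw}
P\ge\frac14\|v\|_4^4\Big(1-\frac{\|v\|_2}{2\sqrt\pi}\Big)-\frac{4\sqrt\pi\,E\,\|v\|_2}{\|v\|_4^4}.
\ee

The third consists of the trace formulas; see \cite[Section 2.1]{BP}. Call $z$ with $\Im z>0$ an eigenvalue if \eqref{kn} has a nonzero solution in $L^2(\R)$ for $\zeta=z$. For $q$ in a dense subset of the Schwartz class there are finitely many eigenvalues $z_j$, and there is a finite positive measure $\Sigma$ on $\R$ such that
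\be\label{trace}
\begin{gathered}
M=4\sum_j(\pi-\arg z_j)+\int d\Sigma,\qquad P=4\sum_j\Im z_j+\int\xi\,d\Sigma,\\
E=-2\sum_j\Im z_j^2+\int\xi^2d\Sigma.
\end{gathered}
\ee
The potential in \cite{BP} is $q(-x)$, and the eigenvalues $\zeta_j$ there correspond to $z_j=-2\bar\zeta_j$.

\begin{proof}[Proof of Lemma~\ref{lem:back}]
From \eqref{kn} we compute
$$
d_x=-\Im z\,\big(|f_2|^2+\tfrac z2|f_1|^2+iq\bar f_1f_2\big).
$$
Taking the imaginary part of $d_x/d$ gives $4\vartheta_x=|S|^2-2\Re(q\bar S)$. Since $\vartheta(\infty)=0$, this is i).

Let $B=i\Gamma S$. The formula for $d_x$ and \eqref{kn} give
$$
\tq=\Gamma^2q+i\Gamma B,\qquad\Gamma_x=\tfrac12(\tq\bar B-B\bar q),\qquad B_x=\bar zq-z\tq.
$$
These three identities say exactly that the bounded matrix
$$
\mathcal T(\zeta)=\begin{pmatrix}\Gamma\zeta-\bar z&B\\ \zeta\bar B/2&\bar\Gamma\zeta-z\end{pmatrix}
$$
maps solutions of \eqref{kn} for $q$ to solutions for $\tq$. The matrix $\mathcal T(\bar z)$ has rank one, and its range is spanned by $(\Gamma f_1,f_2)$. This gives the equation for $\nu$. The formulas \eqref{inv} restate the definitions, so ii) holds.

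Let $z$ be a pole of $m$. Then $f_2(0)=0$, and at $x=0$ we have $B=0$, $\Gamma=\bar z/z$ and $\vartheta=\pi-\arg z$. Thus $\tq(0)=0$. Evaluating $\mathcal T$ at $x=0$ gives \eqref{mm}, and i) gives the identity for $M$.

For the other two identities we may assume that $q\in C_c^\infty(\R^+)$. Indeed, the pole persists under approximation in $H^1$, by Hurwitz's theorem, and $\tq$ converges in $H^1$. The equation \eqref{ric} has a unique formal solution $\mu=\sum_{n\ge1}\mu_n(i\zeta)^{-n}$, with
$$
\mu_1=q,\qquad\mu_2=-q_x+\tfrac i2|q|^2q,\qquad\mu_3=-(\mu_2)_x+i|q|^2\mu_2.
$$
Hence $\Im\int\bar q\mu_2=-P$ and $\Re\int\bar q\mu_3=-E$, and the same holds for $\tq$. The M\"obius map defined by $\mathcal T$ sends $\mu$ to the formal solution $\tilde\mu$. Comparing the logarithmic derivatives of the second components, we obtain the identity of formal series
$$
\tfrac\zeta2(\bar\tq\tilde\mu-\bar q\mu)=\partial_x\log\big(\bar\Gamma-z/\zeta+\tfrac12\bar B\mu\big).
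$$
The integral of the right side over $\R^+$ is $\log(1-z/\zeta)-\log(1-\bar z/\zeta)$ plus a constant. The coefficients of $\zeta^{-1}$ and $\zeta^{-2}$ give $P-\tilde P=4\Im z$ and $E-\tilde E=-2\Im z^2$.
\end{proof}

\end{document}
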